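\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\se}{\mathsf e}
\newcommand{\sJ}{\mathsf J}
\newcommand{\tG}{\widetilde G}
\newcommand{\tH}{\widetilde H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for NLS with Hardy potential]{Soliton resolution with excited states for focusing NLS with Hardy potential}
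\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution far above the ground state for the focusing nonlinear Schr\"odinger equation with the critical Hardy potential in dimensions $3$, $4$ and $5$. Given any $\Lambda$, let the power be sufficiently close to the Sobolev exponent. Then every global solution whose scale-invariant size is eventually at most $\Lambda$ times that of the ground state decomposes, in the energy norm, into a linear wave and at most one standing wave. No symmetry is assumed, and any prescribed number of excited states is covered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behavior of solutions to
\begin{equation}\label{NLS}
i\partial_tu=Hu-|u|^{p-2}u,\qquad H=-\Delta-\frac{c_*}{|x|^2},\qquad x\in\R^d,
\end{equation}
where $c_*=(d-2)^2/4$ is Hardy's constant and $2+4/d<p<2^*=2d/(d-2)$. The soliton resolution conjecture predicts that a bounded solution eventually splits into solitary waves and radiation.

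For Schr\"odinger equations, Tao \cite{Tao04,Tao07} separated the radiation from a part with compactness properties; see also Liu--Soffer \cite{LS} and Jia \cite{Jia}. The main obstacle is to show that the second part consists of solitary waves and not, for example, of breathers. Among non-integrable models, this has been achieved for radial energy-critical waves \cite{DKM,JL} and for the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO}. For the intercritical power nonlinearity, the complete descriptions known to us stop near the lowest solitons. Nakanishi--Schlag \cite{NS} reached slightly above the ground state. Nakanishi \cite{Nak} reached slightly above the first excited state, for radial data of small mass in a potential well.

For inverse square potentials with coupling $c<c_*$, the Strichartz estimates are due to Burq--Planchon--Stalker--Tahvildar-Zadeh \cite{BPST03,BPST04}. Scattering below the ground state was proved by Killip--Murphy--Visan--Zheng \cite{KMVZ} and Lu--Miao--Murphy \cite{LMM}, and in the mass-critical case by Liu \cite{Liu}. Yang--Zeng--Zhang \cite{YZZ} classified solutions at the ground state level for $d=3,4,5$.

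At the coupling $c_*$, the local theory is due to Suzuki \cite{Suz}. Mukherjee--Nam--Nguyen \cite{MNN} proved that the ground state is unique, and obtained criteria for global existence and blow-up below its level. Starting from their work, we prove soliton resolution for \eqref{NLS} up to an arbitrary multiple of that level, when $p$ is close to $2^*$.

\section{Main results}

\subsection{Standing waves}
We take the Friedrichs extension of $H$, with form domain $\cQ$. By a global solution we mean a solution $u\in C([0,\infty);\cQ)$ in the sense of \cite[Definition 1]{MNN}. It conserves the mass and the energy $E(u)=\frac12\|\sqrt Hu\|_2^2-\frac1p\|u\|_p^p$. We measure its size by the scale-invariant quantity
$$
\cN(u)=\|\sqrt Hu\|_2^{s_c}\|u\|_2^{1-s_c},\qquad s_c=\frac d2-\frac2{p-2}.
$$
By \cite[Theorem 1]{MNN}, the equation
\begin{equation}\label{GS}
HQ+Q=|Q|^{p-2}Q
\end{equation}
has exactly one positive radial solution $Q\in\cQ$. The following elementary result provides the excited states.

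\begin{theorem}[Bound states]\label{thm:bound}
Let $3\le d\le5$ and $j\ge0$. For $p<2^*$ close to $2^*$, equation \eqref{GS} has a real radial solution $Q_j\in\cQ$ with exactly $j$ nodes, and $Q_0=Q$. Moreover, $\cN(Q_j)/\cN(Q)$ has a finite limit $\Lambda_j$ as $p\to2^*$, and $1=\Lambda_0<\Lambda_1<\dots\to\infty$.
\end{theorem}

Put $Q_{j,\omega}(x)=\omega^{1/(p-2)}Q_j(\sqrt\omega x)$. Then $e^{i\omega t}Q_{j,\omega}$ solves \eqref{NLS}.

\subsection{Long-time dynamics}

\begin{theorem}[Soliton resolution]\label{thm:main}
Let $3\le d\le5$ and $\Lambda\ge1$. There are $p_0<2^*$ and $j_0$, depending only on $d$ and $\Lambda$, with the following property. Let $p_0<p<2^*$, and let $u$ be a global solution of \eqref{NLS} such that
\begin{equation}\label{size}
\limsup_{t\to\infty}\cN(u(t))\le\Lambda\,\cN(Q).
\end{equation}
Then there is $u_+\in\cQ$ such that one of the following holds as $t\to\infty$.
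\begin{itemize}
\item[(i)] {\em (Scattering).} $\|u(t)-e^{-itH}u_+\|_\cQ\to0$.
\item[(ii)] {\em (Standing wave and radiation).} There are $j\le j_0$, $\omega>0$ and a real function $\theta$ with $\theta'(t)\to\omega$ such that
$$
\big\|u(t)-e^{i\theta(t)}Q_{j,\omega}-e^{-itH}u_+\big\|_\cQ\to0.
$$
\end{itemize}
\end{theorem}

Every $Q_j$ with $\Lambda_j<\Lambda$ occurs in (ii). We assume no symmetry, no closeness to a soliton, and no spectral or genericity condition. Since the radiation tends weakly to zero, we obtain the following consequence.

\begin{corollary}[Absence of breathers]
In the setting of Theorem \ref{thm:main}, assume that $e^{i\theta_n}u(t_n)\to u(0)\neq0$ in $L^2$ for some $t_n\to\infty$ and $\theta_n\in\R$. Then $u=e^{i(\omega t+\theta_0)}Q_{j,\omega}$. In particular, all periodic and almost periodic solutions satisfying \eqref{size} are radial standing waves.
\end{corollary}

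Theorem \ref{thm:main} is not the full conjecture, because $p_0$ depends on $\Lambda$. The restriction $d\le5$ makes the nonlinearity twice differentiable.

Let us describe the proof. The radial part of $u$ solves an equation in the plane. Because the coupling is critical, the nonlinearity there is weak on each dyadic scale, but it acts on about $(2^*-p)^{-1}$ scales. Seen from the length scale on which the solution oscillates in time, the smaller scales form a point source of strength $q(t)$. For a solution that no longer radiates, three facts hold in the limit $p\to2^*$:
\begin{itemize}
\item $q$ has only non-negative frequencies;
\item $|q|$ is constant, because the smaller scales obey the Lane--Emden equation;
\item $\bar q\,\log(-i\partial_t)q$ is real, by conservation of mass.
\end{itemize}
Thus $q$ is an inner function, and a monodromy argument gives $q=ce^{i\omega t}$. We then use the energy to prevent $\omega$ from drifting. Finally, a linearized form of the same three facts shows that the distance to the standing waves is square integrable in time.

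Several tools come from earlier work. Classifying non-radiative solutions is the strategy of Duyckaerts--Kenig--Merle \cite{DKM}. The study of the time spectrum of limit trajectories is due to Komech--Komech \cite{KK}, for a Klein--Gordon field with a point nonlinearity. Point nonlinearities were derived as scaling limits in \cite{CFNT}. We use incoming and outgoing waves as in \cite{Tao04,KTV}, Simon's blow-up proof of H\"older estimates \cite{Sim}, and modulation combined with planar local smoothing as in \cite{Mizu}.

\medskip\noindent\textbf{Organization of the paper.} Section \ref{s3} contains the reduction to the plane and the proof of Theorem \ref{thm:bound}. In Section \ref{s4} we extract limit solutions, and in Section \ref{s5} we show that they are all close to one standing wave. Theorem \ref{thm:main} is proved in Section \ref{s6}.

\medskip\noindent\textbf{Notations.}
\begin{itemize}
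\item We put $\alpha=p-2$, $\alpha_*=4/(d-2)$, $f(z)=|z|^\alpha z$ and $\eps=2-(d-2)\alpha/2$. Thus $s_c=1-\eps/\alpha$, and $\eps\to0$ as $p\to2^*$.
\item Functions of $r>0$ are radial functions on $\R^2$. Their norms and inner products refer to $r\,dr$, and $\delta_\rho$ is the unit mass at $r=\rho$. The letters $J_\nu,I_\nu,K_\nu$ denote Bessel functions, and $\hat g(k)=\int J_0(kr)g\,r\,dr$.
\item We also regard functions of $r$ as functions of $\sigma=\sigma_r=\eps\log r$. We put
$$b=e^{-|\sigma|/2},\qquad b_-=\min(1,e^{\sigma/2}),\qquad \ell=1+|\log r|,\qquad\gamma=1/8.$$
\item Implicit constants depend only on $d$ and $\Lambda$ (or $j$), unless indicated by a subscript. The symbol $o(1)$ refers to $\eps\to0$. We always take $\eps$ small.
\end{itemize}

\section{Reduction to a planar problem}\label{s3}

The substitution $u=\eps^{2/\alpha}|x|^{-(d-2)/2}v(|x|)$ identifies the radial part of $\cQ$ with $H^1_{\rm rad}(\R^2)$, and $H$ with $-\Delta$. For radial solutions, \eqref{NLS} becomes
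\begin{equation}\label{planar}
iv_t+\Delta v+F(v)=0,\qquad F(v)=\eps^2r^{\eps-2}f(v).
\end{equation}
This equation is invariant under $v\mapsto\lambda^{\eps/\alpha}v(\lambda^2t,\lambda r)$. The energy is a multiple of
$$
\cE(v)=\eps\int_\R\Big(\frac12|v_\sigma|^2-\frac1pe^\sigma|v|^p\Big)d\sigma .
$$
The kernel of $(\xi-\Delta)^{-1}$ is $G(\xi;r,r')=I_0(\mu r_<)K_0(\mu r_>)$. Here $\mu=\sqrt\xi$, $\Re\mu\ge0$, and $r_<,r_>$ are the smaller and the larger of $r,r'$. The Bessel asymptotics give
\begin{equation}\label{Green}
G=\log_+\frac1{|\mu|r_>}+O(1),\qquad|G|\lesssim|\mu r_>|^{-1/2}.
\end{equation}

\subsection{Construction of bound states}
Consider the planar Lane--Emden equation in logarithmic variables,
\begin{equation}\label{LE}
\Theta''+e^\sigma|\Theta|^{\alpha_*}\Theta=0.
\end{equation}
Solutions that are bounded at $-\infty$ satisfy a Volterra equation, so they are determined by their limit there. Let $\Theta$ be the one with limit $1$. The one with limit $a\in\C$ is $\Theta_a=a\,\Theta(\cdot+\alpha_*\log|a|)$.

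The function $\Theta$ has infinitely many zeros $\zeta_0<\zeta_1<\cdots$, all simple. Indeed, an eventually positive solution would be concave, hence non-decreasing, and then $\Theta''\to-\infty$, which is absurd. Put
$$
P_j(\sigma)=e^{\zeta_j/\alpha_*}\Theta(\sigma+\zeta_j)\mathbf 1_{\sigma\le0},\quad q_j=-P_j'(0^-)\ne0,\quad e_j=\Big(\frac12-\frac1{2^*}\Big)\int|P_j'|^2d\sigma .
$$
The numbers $e_j$ increase strictly to infinity, and $\int|P_j'|^2=\int e^\sigma|P_j|^{2^*}$.

For $a>0$, linearize \eqref{LE} at $\Theta_a$. The solutions that are bounded at $-\infty$ are the real combinations of $\Theta_a+\alpha_*\Theta_a'$ and $i\Theta_a$. Since the zeros of $\Theta_a$ are simple,
\begin{equation}\label{nondeg}
\Theta_a+\alpha_*\Theta_a'\ \text{ and }\ \Theta_a\ \text{ have no common zero.}
\end{equation}

\begin{lemma}\label{lem:Phi}
Fix $j$. There is a real solution $\Phi$ of $(1-\Delta)\Phi=F(\Phi)$ with
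\begin{gather}
\|\Phi-P_j\|_\infty\lesssim\eps,\qquad|\Phi_\sigma-P_j'|\lesssim r+\eps e^\sigma\quad(r<1),\label{Phi1}\\
|\Phi|\lesssim\eps\ell e^{-r/4},\qquad|r\Phi_r|\lesssim\eps e^{-r/4},\qquad\frac{\Phi}{\eps q_j}\to K_0\ \text{ in }C^1_{\rm loc}(0,\infty).\label{Phi2}
\end{gather}
\end{lemma}

\begin{proof}
We work with bounded continuous real functions. By \eqref{Green} and $\int G(1;r,r')r'dr'=1$, the map $\Phi\mapsto G(1)F(\Phi)$ differs by $O(\eps)$, in $C^1$ on bounded sets, from
$$
T\Phi(\sigma)=\int_{-\infty}^0\big(-\max(\sigma,\sigma')\big)_+e^{\sigma'}|\Phi|^{\alpha_*}\Phi\,d\sigma'.
$$
We have $TP_j=P_j$. The operator $T'(P_j)$ is compact, and $1-T'(P_j)$ is injective by \eqref{nondeg}, since $P_j(0)=0$. The inverse function theorem gives a fixed point $\Phi=P_j+O(\eps)$.

The maximum principle gives $|\Phi|\lesssim\eps K_0(r/2)$ for $r\ge1$. Hence $F(\Phi)/\eps$ is bounded in $L^1$ and tends to $q_j\delta_0$. Now \eqref{Phi2} follows from $\Phi=G(1)F(\Phi)$. The second bound in \eqref{Phi1} follows from $r\Phi_r=\int_0^r(\Phi-F(\Phi))r'dr'$.
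\end{proof}

We write $\Phi_\omega=\omega^{\eps/(2\alpha)}\Phi(\sqrt\omega\,\cdot)$. By Lemma \ref{lem:Phi},
\begin{equation}\label{EPhi}
\cE(\Phi_\omega)=\omega^{\eps/\alpha}\cE(\Phi),\qquad\cE(\Phi)=\eps e_j+O(\eps^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $Q_j=\eps^{2/\alpha}r^{-(d-2)/2}\Phi$, and fix a small $r_0>0$. Then $q_j\Phi>0$ on $[r_0,1]$ by \eqref{Phi2}, and on $[1,\infty)$ by the maximum principle. On $(0,r_0)$, \eqref{Phi1} shows that $\Phi$ has exactly one zero near each of the $j$ negative zeros of $P_j$. There is no zero near $\sigma=0$, where $q_j\Phi$ is decreasing. Thus $Q_j$ has $j$ nodes, and $Q_0=Q$ by uniqueness. Finally,
\begin{equation}\label{NQ}
\cN(Q_j)=|\mathbb S^{d-1}|^{1/2}\eps^{2/\alpha+1/2}\big(\|P_j'\|_{L^2(d\sigma)}+o(1)\big),
\end{equation}
so $\Lambda_j=(e_j/e_0)^{1/2}$.
\end{proof}

\subsection{The non-radial part}
From now on $u$ satisfies \eqref{size}. Let $\Pi$ be the average over rotations. Write $u_{\rm r}=\Pi u=\eps^{2/\alpha}r^{-(d-2)/2}v$ and $u_\perp=u-u_{\rm r}$. On the kernel of $\Pi$, the norms of $\cQ$ and $H^1(\R^d)$ are equivalent.

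We rescale so that $\|u\|_2=\eps^{2/\alpha+1/2}$. By \eqref{NQ}, after a translation in time, $\|u(t)\|_\cQ\lesssim\eps^{2/\alpha+1/2}$ for all $t\ge0$. Hence
\begin{equation}\label{H1}
\|v(t)\|_{H^1}^2\lesssim\eps,\qquad|v|^2\lesssim1+|\sigma|\ \ (r\le1),\qquad|v|^2\lesssim\eps/r\ \ (r\ge1).
\end{equation}
Since $\alpha_*>1$, this implies
\begin{equation}\label{env}
e^\sigma\big(|v|^{\alpha-1}+|v|^p\big)\lesssim b.
\end{equation}

\begin{lemma}\label{lem:perp}
The function $e^{itH}u_\perp(t)$ converges in $\cQ$ as $t\to\infty$, and $\cE(v(t))$ converges. Moreover $iv_t+\Delta v+F(v)+\se=0$, where $\se\in L^1_tL^2$, the integral $\int_0^\infty e^{-it\Delta}\se\,dt$ converges in $H^1$, and $\se(t)\to0$ in $L^1_{\rm loc}(0,\infty)$.
\end{lemma}

\begin{proof}
{\bf Step 1: Linear estimates.} Let $B_\nu=-\Delta+\nu^2r^{-2}$ act on radial functions in $\R^2$. The resolvent estimate of \cite{BPST04} reads
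\begin{equation}\label{res}
\|r^{-1}(B_\nu+\xi)^{-1}r^{-1}\|_{L^2\to L^2}\lesssim1\qquad(\xi\notin(-\infty,0]).
\end{equation}
Its proof is uniform in $\nu\ge2/5$. Indeed, it suffices to consider boundary values at real $\xi$, and for $\xi\ge0$ we use $B_\nu\ge\nu^2r^{-2}$. For $\xi=-k^2$, write the solution of $(B_\nu+\xi)w=g$ as $r^{-1/2}e^{\pm ikr}\psi$ and multiply the equation for $\psi$ by $r\bar\psi'$. This gives
$$\int\big(|\psi'|^2+(\nu^2-\tfrac14)r^{-2}|\psi|^2\big)dr\le2\|rg\|_2\|\psi'\|_{L^2(dr)},$$
and Hardy's inequality on the half-line yields \eqref{res}.

Let $S=L^2_tL^{2^*,2}(\R^d)$, with dual $S'$. If $\Pi w=0$ and $(i\partial_t-H)w=g$, we claim that
\begin{equation}\label{Str}
\|\nabla^nw\|_{S\cap L^\infty_tL^2}\lesssim\|\nabla^nw(0)\|_2+\|\nabla^ng\|_{S'},\qquad n=0,1.
\end{equation}
The case $n=0$ is due to Mizutani \cite{Miz}. We use the argument of \cite{RS}. The Poincar\'e inequality on spheres gives $\|w/r\|_q\lesssim\|\nabla w\|_q$, also with radial weights and in Lorentz spaces. Let $w^0$ solve the free equation with the same data and source. It satisfies \eqref{Str} by \cite{KT}, so $r^{-1}\nabla^nw^0$ is controlled in $L^2_{t,x}$. The difference $w-w^0$ has zero data and source $-c_*r^{-2}w^0$.

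On spherical harmonics of degree $l\ge1$, $H$ acts as $B_\nu$ with $\nu^2=l(l+d-2)\ge2$. Moreover $(\partial_r\pm\nu/r)B_\nu=B_{\nu\mp1}(\partial_r\pm\nu/r)$. So \eqref{res} and Plancherel's theorem in time control $r^{-1}\nabla^n(w-w^0)$ in $L^2_{t,x}$. Hence $\nabla^n(r^{-2}w)$ is controlled in $S'$, and the free estimate gives \eqref{Str}. The same proof gives \eqref{Str} with $n=0$ for $H+r^{-2}$ on radial functions, where $\nu=1$.

\medskip\noindent{\bf Step 2: Nonlinear estimates.} Put $g=f(u)-f(u_{\rm r})$ and $W=|u_{\rm r}|+|u_\perp|$. Let $\mathcal A=\partial_r+\frac{d-2}{2r}$, so that $\|\mathcal Au_{\rm r}\|_2=\|\sqrt Hu_{\rm r}\|_2$. Then
$$
|g|+\frac{|g|}r+|\nabla g|\lesssim W^\alpha\Big(|u_\perp|+\frac{|u_\perp|}r+|\nabla u_\perp|\Big)+W^{\alpha-1}|u_\perp|\,|\mathcal Au_{\rm r}|.
$$
By \eqref{env}, $|u_{\rm r}|^\alpha\lesssim\eps^2r^{-2}$. Hence $\|W^\alpha\|_{L^{d/2,\infty}}=o(1)$. Next,
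\begin{equation}\label{Ld}
\|W^{\alpha-1}u_\perp\|_{L^{d,\infty}}\lesssim\|u_\perp\|_{W^{1,2^*}}.
\end{equation}
Indeed, $\|u_\perp\|_{\alpha d}^\alpha\lesssim\|u_\perp\|_{H^1}^{\alpha-1}\|u_\perp\|_{W^{1,2^*}}$. Also, $|u_{\rm r}|^{\alpha-1}$ is bounded by $r^{-1/2}(1+r^{-1})$, $1+r^{-1}$ and $1+r^{-1/2}$ for $d=3,4,5$ respectively. We then use $u_\perp/r\in L^{2^*}$ if $d=3,4$, and $W^{1,2^*}\subset L^5\cap L^{10}$ if $d=5$.

It follows that $g$, $g/r$ and $\nabla g$ are bounded in $S'$ by $o(1)(\|u_\perp\|_S+\|\nabla u_\perp\|_S)$. For given $u_{\rm r}$, we can therefore solve the equation for $u_\perp$ in a small ball for the norms in \eqref{Str}, by contraction in the metric of $S$. Since $u_\perp\in S$ locally in time, the same difference estimate shows that $u_\perp$ is this solution. Thus $u_\perp,\nabla u_\perp\in S$, and $u_\perp$ scatters by \eqref{Str}.

We have $\se=\eps^{-2/\alpha}r^{(d-2)/2}\Pi g$. The term of $g$ that is linear in $u_\perp$ has average zero, so $|\Pi g|\lesssim\Pi(W^{\alpha-1}|u_\perp|^2)$. This lies in $L^1_tL^2$ by \eqref{Ld}. Moreover $\mathcal A\Pi g\in S'$, and $\mathcal AH=(H+r^{-2})\mathcal A$ on radial functions. Step 1 then gives the convergence in $H^1$.

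Finally, $u_\perp\in S$ is uniformly continuous in $L^p$ and bounded in $L^2$, so $\|u_\perp(t)\|_p\to0$. Hence $\|g(t)\|_{p'}\to0$, and $E(u)-E(u_{\rm r})-\frac12\|\sqrt Hu_\perp\|_2^2\to0$. This proves the remaining claims.
\end{proof}

\section{Limit solutions}\label{s4}

\subsection{A solution operator without radiation}
Write $xJ_1(x)=\sJ_+(x)+\sJ_-(x)$, where
$$|(x\partial_x)^n(e^{\mp ix}\sJ_\pm)|\lesssim_n\min(x^2,x^{1/2}).$$
Such a splitting is given by the Hankel functions for large $x$ and by $\frac12xJ_1$ for small $x$. Let $\varphi_N$, $N\in2^{\mathbb Z}$, be a dyadic partition of unity. Define $\cK=\sum_N\cK_N$ by
$$
\cK_Ng(t,r)=i\int_\R\sgn\tau\int_0^\infty\varphi_N(k)\,\sJ_{-\sgn\tau}(kr)\,e^{-i\tau k^2}\hat g(t-\tau,k)\,k\,dk\,d\tau .
$$
Let $\kappa^N(\tau)$ be the integrand of the $\tau$-integral when $r=1$ and $\hat g=1$. The phase has no critical point, so for $\tau\ne0$ and any $M$,
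\begin{equation}\label{kapN}
|\kappa^N|+N^{-2}|\partial_\tau\kappa^N|\lesssim_M N^2\min(N^2,N^{-M})\la N^2\tau\ra^{-M}.
\end{equation}
Hence $\kappa=\sum\kappa^N$ satisfies $|\kappa|+|\kappa'|\lesssim\la\tau\ra^{-2}$ for $\tau\neq0$. Integrating first in $\tau$, we find
\begin{equation}\label{kaphat}
\int\kappa(\tau)e^{-i\xi\tau}d\tau=\sum_N\int\varphi_N\frac{k^2J_1(k)}{k^2+\xi}dk=\sqrt\xi K_1(\sqrt\xi)\quad(\xi>0),
\end{equation}
and so $\int\kappa=1$. We put $\kappa_r(\tau)=r^{-2}\kappa(\tau/r^2)$. Convolutions are always in time.

We may add any $\varphi\in C_c^\infty(0,\infty)$ to $\sJ_-$ and subtract it from $\sJ_+$. This changes $\kappa$ by $i\int\varphi e^{-i\tau k^2}k\,dk$, whose Fourier transform is an arbitrary test function on $(-\infty,0)$. Consequently:
\begin{itemize}
\item[(S)] If $|q|\lesssim\la t\ra^\gamma$ and $\kappa*q$ is independent of the splitting up to additive constants, then $q$ has spectrum in $[0,\infty)$. If in addition $q$ takes values in a line $c\R$, then its spectrum is contained in $\{0\}$, so $q$ is constant.
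\end{itemize}

Put $M_g(t,r)=\int_0^rg\,r'dr'$ and $[g](t,R)=\int_R^{2R}(|g|+|rg_r|)\,r\,dr$.

\begin{lemma}\label{lem:K}
Fix $(t,r)$. Assume that $[g](t',R)\le A\,b(R)\la(t'-t)/r^2\ra^\gamma$ for all $t'$ and $R$. Then
\begin{align}
|\cK_Ng(t,r)|&\lesssim A\eps^{-1}b_-(r)\min(Nr,1/(Nr))^{1/2},\label{K1}\\
|\cK g(t,r)-(\kappa_r*M_g)(t,r)|&\lesssim A\,b(r),\label{K2}\\
|\cK g(t+h,r)-\cK g(t,r)|&\lesssim A\eps^{-1}(|h|/r^2)^{1/4}.\label{K3}
\end{align}
If $g$ does not depend on time, then $\cK g=M_g$.
\end{lemma}

\begin{proof}
We use only that $b(R)\le b(r)\max(R/r,r/R)^{1/4}$ and that the sum of $b(R)$ over dyadic $R\le r$ is $O(b_-(r)/\eps)$. So we may rescale to $r=1$. Split $g$ smoothly into pieces supported in $[R/2,2R]$, with $R$ dyadic. For one piece, normalized by $[g]\le\la t'-t\ra^\gamma$, we claim that $\mathcal R_N=\cK_Ng-\kappa^N*M_g$ satisfies
\begin{equation}\label{RN}
|\mathcal R_N|+N^{-2}|\partial_t\mathcal R_N|\lesssim\min(N,1/N)^{1/2}\min(R,1/R)^{1/2}.
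\end{equation}
Let $\la\tau\ra^\gamma I(\tau)$ denote the $k$-integral in the definition of $\cK_N$. If $R\le1/4$, we replace $\hat g(k)$ in it by $\hat g(k)-\hat g(0)$, which accounts for $\kappa^N*M_g$. For larger $R$, that term is present only if $R\sim1$, and it satisfies \eqref{RN} by \eqref{kapN}.

{\em Case $R\le1/4$.} The function $J_0(kr')-1$ is $kr'$ times a bounded average of the functions $e^{ikx}$, $|x|\le1/2$. The phase still has no critical point, so $|I|$ is bounded by $NR$ times the right side of \eqref{kapN}.

{\em Case $R\ge1/2$, $NR\le1$.} Here $\hat g$ is a symbol on $k\sim N$, so $|I|\lesssim N^4\la N^2\tau\ra^{-M}$.

{\em Case $R\ge1/2$, $NR>1$.} Write $\hat g=-k^{-1}\int J_1(kr')g_r\,r'dr'$ and split $J_1$ into Hankel functions. By van der Corput's lemma, and by integration by parts when $N|\tau|\gg R$,
$$
|I|\lesssim N^2\min(N^2,N^{1/2})(NR)^{-3/2}\la N^2\tau\ra^{-1/2}\la N\tau/R\ra^{-M}.
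$$
Therefore $\int\la\tau\ra^\gamma|I|d\tau\lesssim\min(N,N^{-1/2})R^{-1}\la R/N\ra^\gamma$.

In each case, $\int\la\tau\ra^\gamma|I|d\tau+N^{-2}|I(0^\pm)|$ is bounded by the right side of \eqref{RN}. A time derivative produces a factor $-ik^2$ and the jump at $\tau=0$. This proves \eqref{RN}.

Summing over $R$ and using \eqref{kapN}, we get \eqref{K1} and \eqref{K2}. We also get \eqref{K1} for $N^{-2}\partial_t\cK_Ng$. For $|h|\le1$, \eqref{K3} then follows from
$$\sum_N\min(1,N^2|h|)\min(N,1/N)^{1/2}\lesssim|h|^{1/4}.$$
For $|h|\geq1$ it follows from \eqref{K1} at the times $t$ and $t+h$. If $g$ does not depend on time, then $\cK_Ng=\int\varphi_N\,rJ_1(kr)\hat g\,dk$, and these terms sum to $M_g$.
\end{proof}

\subsection{The limit set}
Let $\Omega$ be the set of locally uniform limits on $\R\times(0,\infty)$ of $v(t_n+\cdot)$, with $t_n\to\infty$. We call its elements {\em limit solutions}. By \eqref{H1} and the equation, the translates of $v$ are locally equicontinuous. So $\Omega$ is nonempty, compact, connected and invariant under time translations. Its elements satisfy \eqref{planar}, \eqref{H1} and \eqref{env}. These bounds give $[F(w)]\lesssim\eps^2b$, both for $w=v$ and for $w\in\Omega$.

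\begin{lemma}\label{lem:Omega}
There is $v_+\in H^1$ such that, whenever $v(t_n+\cdot)\to w\in\Omega$,
\begin{equation}\label{H1conv}
\|\partial_r(v(t_n)-e^{it_n\Delta}v_+-w(0))\|_2\to0.
\end{equation}
The energy $\cE(w(t))=\cE_\infty$ is the same for all $w\in\Omega$ and all $t$. Moreover, for every splitting $\sJ_\pm$,
\begin{equation}\label{rep}
-rw_r=\cK F(w),\qquad\|w_r(t)\|_{L^2(r>R)}\lesssim R^{-1/4}\quad(R\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde v=v+i\int_t^\infty e^{i(t-t')\Delta}\se\,dt'$. Then $\tilde v-v\to0$ in $H^1$, and $i\tilde v_t+\Delta\tilde v=-F$ with $F=F(v)$. We extend $F$ by zero to $t<0$.

Let $\hat\psi\in C_c^\infty(0,\infty)$. Then $e^{it\Delta}\psi$ is $O(t^{-1})$ everywhere and $O(t^{-2})$ on $r\le ct$, while $\int_{ct}^\infty|F|r\,dr=O(t^{-\eps/2})$. So $\la F,e^{it\Delta}\psi\ra$ is integrable, and $e^{-it\Delta}\tilde v$ has a weak limit $v_+$ in $H^1$. Hence $\rho=\tilde v-e^{it\Delta}v_+$ has the two weak representations
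$$
\rho(t)=-i\int_t^\infty e^{i(t-t')\Delta}F\,dt'=e^{it\Delta}\rho(0)+i\int_0^te^{i(t-t')\Delta}F\,dt'.
$$
Write $-r\partial_r=\mathcal P_++\mathcal P_-$, where $\mathcal P_\pm g=\int\sJ_\pm(kr)\hat g\,k\,dk$. We apply $\mathcal P_+$ to the first representation and $\mathcal P_-$ to the second. For the part $\rho^>$ of $\rho$ with frequencies $N>N_0$, this gives
$$
-r\partial_r\rho^>(t)=\sum_{N>N_0}\cK_NF(t)+\mathcal P_-e^{it\Delta}\rho^>(0).
$$

The operator $\mathcal P_-:\dot H^1\to L^2(dr/r)$ is bounded. This follows from Plancherel's theorem and Schur's test, because $\sJ_-(x)/x=cx^{-1/2}e^{-ix}+O(\min(x^{-1/2},x^{-3/2}))$. By non-stationary phase and density, the last term therefore tends to zero in $L^2(dr/r)$.

By \eqref{K1}, the sum is dominated by $b_-\la N_0r\ra^{-1/2}\in L^2(dr/r)$. At $t=t_n$ it converges pointwise to $\sum_{N>N_0}\cK_NF(w)(0)$, by dominated convergence in the proof of Lemma \ref{lem:K}. The remaining frequencies contribute $O(N_0)$ in $\dot H^1$. This proves \eqref{H1conv} and the identity in \eqref{rep}. The choice $N_0\sim R^{-1/2}$ gives the tail bound.

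Finally, \eqref{H1conv} and \eqref{env} give $\cE(w(0))=\lim\cE(v(t))-\frac12\|\partial_rv_+\|_2^2$.
\end{proof}

\subsection{A-priori estimates}
For $w\in\Omega$ put
$$
y=-w_\sigma=-\frac{rw_r}\eps,\qquad m=\frac{M_{F(w)}}\eps=\int_{-\infty}^\sigma e^{\sigma'}f(w)\,d\sigma'.
$$
Lemmas \ref{lem:K} and \ref{lem:Omega} give
\begin{gather}
|y|+|m|\lesssim b_-,\qquad|w|\lesssim1,\qquad|y-\kappa_r*m|\lesssim\eps b,\label{B1}\\
|y(t,r)-y(t',r)|+\eps^{-1}|w(t,r)-w(t',r)|\lesssim(|t-t'|/r^2)^{1/4}.\label{B2}
\end{gather}
The bound for $w$ in \eqref{B2} is obtained by integrating from $r=\infty$.

Let $\|z\|_X=\|z\|_\infty+\|rz_r\|_\infty$. Since $\alpha>1$, \eqref{env} implies
\begin{equation}\label{Fdiff}
\begin{gathered}
{}[F(w(t))-F(w(t'))]\lesssim\eps^2b\,\|w(t)-w(t')\|_X,\\
[F(w(t))]\lesssim\eps^2b\,\|w(t)\|_X^2.
\end{gathered}
\end{equation}
We define the {\em scale} $\lambda(t)$ of $w$ by
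$$
\lambda(t)^{-2\gamma}=\sup_{t'\ne t}\frac{\|w(t')-w(t)\|_X}{|t'-t|^\gamma}.
$$

\begin{lemma}\label{lem:scale}
We have $\sigma_{\lambda(t)}\ge-C$ for all $t$. If $r\le\lambda(t)$ and $\sigma\le3$, then with $a=w(t,0^+)$,
\begin{gather}
|y-m|+\eps^{-1}|\Im(\bar wm)|\lesssim(r/\lambda(t))^{2\gamma},\label{B3}\\
|w-\Theta_a|+e^{-\sigma}|m+\Theta_a'|\lesssim\eps.\label{B4}
\end{gather}
If $w\ne0$, then $\lambda$ is finite everywhere, and $\sigma_{\lambda(t)}\le1$ for some $t$.
\end{lemma}

\begin{proof}
Let $D_h=\sup_t\|w(t+h)-w(t)\|_X\lesssim1$. By \eqref{Fdiff} and \eqref{K1}, $|y(t+h)-y(t)|\lesssim b_-D_h$. We use this for $r\le r_0=e^{-C/\eps}$, with $C$ large, and \eqref{B2} for $r\ge r_0$. This gives $D_h\le\frac12D_h+O(\eps)(|h|/r_0^2)^{1/4}$. Hence $\lambda\gtrsim r_0$.

Since $\cK g=M_g$ for time-independent $g$, we have
$$\eps(y-m)(t)=\cK\big(F(w)-F(w(t))\big)(t).$$
So \eqref{Fdiff} and \eqref{K1} give the bound on $y-m$. The second bound in \eqref{B3} follows by integrating $\partial_\sigma\Im(\bar wm)=\Im((\bar m-\bar y)m)$. Next,
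$$w_\sigma=-m+O((r/\lambda)^{2\gamma}),\qquad m_\sigma=e^\sigma(|w|^{\alpha_*}w+O(\eps)),$$
and Gronwall's inequality gives \eqref{B4}.

Suppose that $\sigma_{\lambda(t)}>1$ for all $t$. This includes the case where $\lambda$ is infinite at some time, since then $w$ is stationary. By \eqref{B4} and \eqref{H1}, $\Theta_a=o(1)$ on $[0,1]$. Hence $a=o(1)$ and $\mu=\sup_t\|w(t)\|_X=o(1)$. By \eqref{Fdiff} and \eqref{K1}, $|w_\sigma|\lesssim\mu^2b_-$. If $\mu>0$, then \eqref{H1} gives $|w|\lesssim\mu^2$ for $\sigma\ge\log(1/\mu)$. Thus $\mu\lesssim\mu^2\log(1/\mu)$, which is impossible. So $w=0$.
\end{proof}

\section{Rigidity of limit solutions}\label{s5}

\subsection{The limiting problem}

\begin{lemma}[Rigidity of the point source]\label{lem:inner}
Let $q$ be continuous and non-constant, with $|q|=1$ and spectrum in $[0,\infty)$. Let $U$ be continuous on $\R\times(0,\infty)$ and satisfy
$$iU_t+\Delta U=0,\qquad-rU_r=\kappa_r*q.$$
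Assume that $U+q\log r\to\phi$ locally uniformly in $t$ as $r\to0$, and that $\Im(\bar\phi q)=0$. Then $q=ce^{i\omega t}$ and $U=qK_0(\sqrt\omega r)$ for some $\omega>0$.
\end{lemma}

\begin{proof}
The function $q$ extends boundedly and holomorphically to the upper half-plane. By reflection it is meromorphic on $\C$, with poles only in the open lower half-plane. From \eqref{kaphat} and $K_0(r\sqrt\xi)=\int_0^\infty e^{-r^2/4\eta-\eta\xi}\frac{d\eta}{2\eta}$ we get
$$
-rU_r=\int_0^\infty\partial_\eta\big(e^{-r^2/4\eta}\big)\,q(t+i\eta)\,d\eta.
$$
The equation for $U$ then gives $U_t=\int_0^\infty e^{-r^2/4\eta}q'(t+i\eta)\frac{d\eta}{2\eta}$. This integral converges because $|q'(t+i\eta)|\le1/\eta$. Letting $r\to0$, we find $2\phi'=\Psi+Cq'$ on $\R$, where
$$
\Psi(z)=\int_0^\infty\big(q'(z+i\eta)-q'(z)\mathbf 1_{\eta<1}\big)\frac{d\eta}\eta .
$$
The function $\Psi$ is holomorphic outside the vertical rays that descend from the poles of $q$. In particular, $\phi$ extends holomorphically to the upper half-plane. Since $\phi=\bar\phi q^2$ on $\R$, the formula $\overline{\phi(\bar z)}q(z)^2$ continues $\phi$ meromorphically to $\C$. Thus $\Psi$ is meromorphic on $\C$ as well.

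Suppose that $q$ has a pole. Take a pole $z_0$ that is the highest one on its vertical line. At points $z$ slightly below $z_0$, the limits of $\Psi$ from the left and from the right differ by
$$2\pi i\operatorname*{Res}_{\zeta=z_0}\frac{q'(\zeta)}{\zeta-z}.$$
Up to a nonzero factor, this is the principal part of $q'$ at $z_0$. It does not vanish identically, which is a contradiction.

So $q$ has no poles, and by reflection it has no zeros. In the upper half-plane, $-\log|q|$ is then a positive harmonic function that vanishes on $\R$. Hence it equals $\omega\Im z$, and $q=ce^{i\omega t}$. The formulas for $U_r$ and $U_t$ give $U=qK_0(\sqrt\omega r)+c'$. Finally, $\Im(\bar\phi q)=0$ forces $c'=0$.
\end{proof}

\subsection{Good times}
Put $P_{j,\lambda}(\sigma)=e^{-\sigma_\lambda/\alpha_*}P_j(\sigma-\sigma_\lambda)$. Let $C_0$ be a large constant depending on $d$ and $\Lambda$.

\begin{definition}
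Let $w\ne0$ be a limit solution and $\lambda=\lambda(t_0)$. The time $t_0$ is {\em $\delta$-good} if $\sigma_\lambda\le1$ and there are $j\le C_0$, $\omega\in[1/C_0,C_0]$ and $|c|=1$ such that, for $|t|\le1/\delta$ and $t'=t_0+\lambda^2t$,
\begin{gather*}
|w(t')-ce^{i\omega t}P_{j,\lambda}|\le\delta\ \text{ on }r\le\lambda,\qquad|\lambda(t')/\lambda-1|\le\delta,\\
\big\|\eps^{-1}w(t',\lambda\,\cdot)-ce^{i\omega t}e^{-\sigma_\lambda/\alpha_*}q_jK_0(\sqrt\omega\,\cdot)\big\|_{C^1[\delta,1/\delta]}\le\delta.
\end{gather*}
\end{definition}

\begin{lemma}\label{lem:blow}
Let $w_n\neq0$ be limit solutions with $\eps_n\to0$ and scales $\lambda_n(t)$. Put $\lambda_n=\lambda_n(0)$. Assume that $\sigma_{\lambda_n}\le2$ and
\begin{equation}\label{hyp}
\liminf_{n\to\infty}\inf_{|t|\le L}\lambda_n(\lambda_n^2t)/\lambda_n>0\quad\text{for every }L.
\end{equation}
Then for each $\delta>0$, the time $0$ is $\delta$-good for all large $n$.
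\end{lemma}

\begin{proof}
It suffices to argue along subsequences.

\medskip\noindent{\bf Step 1.} Let $t_n=O(\lambda_n^2)$, $\rho_n/\lambda_n\to0$ and $\eta_n=(\rho_n/\lambda_n)^{2\gamma}$. We show that
$$
z_n(t)=\eta_n^{-1}\big(w_n(t_n+\rho_n^2t)-w_n(t_n)\big)\to0\quad\text{in $X$, for every }t.
$$

By \eqref{hyp}, $\|z_n(t)\|_X\le C|t|^\gamma$ on $\R$, and the $z_n$ are uniformly H\"older on bounded intervals. Let $g_n=(F(w_n)-F(w_n(t_n)))/\eta_n$. Then
$$-r\partial_rz_n(t)=\cK g_n(t_n+\rho_n^2t)-\cK g_n(t_n).$$
For bounded $t$, Lemma \ref{lem:K} applies with $A=C\eps_n^2\max(1,r/\rho_n)^{2\gamma}$. For $r\le\rho_n$, \eqref{K1} gives $|\partial_\sigma z_n|\le Cb_-$. For $r\ge\rho_n$, \eqref{K3} gives $|\partial_\sigma z_n|\le C(\rho_n/r)^{1/4}$, and hence $|z_n|\le C\eps_n$. In particular $\|r\partial_rz_n\|_\infty\to0$, and we are done if $\sigma_{\rho_n}\to-\infty$.

Otherwise let $\sigma_{\rho_n}\to\sigma_0$. Then $z_n\to z$ uniformly in $\sigma$ and locally uniformly in $t$, and $z=0$ for $\sigma\ge\sigma_0$. By \eqref{B4}, $w_n(t_n)\to\Theta_a$ on $\sigma\le\sigma_0$. After a change of phase, $a\ge0$. Let $f_*(z)=|z|^{\alpha_*}z$ and
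$$m^\sharp(t,\sigma)=\int_{-\infty}^\sigma e^{\sigma'}f_*'(\Theta_a)z(t)\,d\sigma',\qquad q(t)=m^\sharp(t,\sigma_0).$$
For $\sigma<\sigma_0$, the kernel $\kappa_{r/\rho_n}$ is an approximate identity, so \eqref{K2} gives $z_\sigma=-m^\sharp$. Thus $z(t)$ solves the linearization of \eqref{LE} and vanishes at $\sigma_0$. If $a=0$, then $z=0$. If $a>0$, \eqref{nondeg} shows that $z(t)$ is a real multiple of one fixed function. So $q$ takes values in a line.

At $r=\rho_n$, \eqref{K2} gives $-\partial_\sigma z_n(t)\to\kappa*q(t)-\kappa*q(0)$ for every splitting. By (S), $q$ is constant, so $q=q(0)=0$. Then $z(t)$ has zero Cauchy data at $\sigma_0$, and $z=0$.

\medskip\noindent{\bf Step 2.} Let $\sigma_{\lambda_n}\to\sigma_0\in[-C,2]$. By \eqref{hyp}, \eqref{B1} and \eqref{H1}, $w_n(\lambda_n^2t)\to V(t)$ uniformly in $\sigma$ and locally uniformly in $t$. The limit vanishes for $\sigma\ge0$. It is independent of $t$ for $\sigma\ge\sigma_0$, by \eqref{B2}. It equals $\Theta_{a(t)}$ for $\sigma\le\sigma_0$, by \eqref{B4}, and $a$ is continuous.

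In the supremum defining the scale, short time increments are negligible by Step 1, and long ones are negligible because $\|w_n\|_X\lesssim1$. Therefore, locally uniformly in $t$,
\begin{equation}\label{scaleconv}
\Big(\frac{\lambda_n}{\lambda_n(\lambda_n^2t)}\Big)^{2\gamma}\to\sup_{t'\neq t}\frac{\|V(t')-V(t)\|_\infty}{|t'-t|^\gamma}.
\end{equation}
Taking $t=0$, we see that $V$ is not stationary. Since $V(t,\sigma_0)$ is constant, the function $q(t)=-\Theta_{a(t)}'(\sigma_0)$ is not constant.

By \eqref{B1}, $y_n(\lambda_n^2t,\lambda_nr)\to\kappa_r*q$ for every splitting. By (S), $q$ has spectrum in $[0,\infty)$, and its values do not lie in a line $c\R$. If $V(t,\sigma_0)$ were nonzero, $q(t)$ would be a real multiple of this constant. So $V(t,\sigma_0)=0$, and by continuity $\sigma_0+\alpha_*\log|a(t)|=\zeta_j$ for a fixed $j$. In particular, $|q|=e^{-\sigma_0/\alpha_*}|q_j|$ is constant. Also $\sigma_0\le0$, because $V$ vanishes for $\sigma\ge0$.

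\medskip\noindent{\bf Step 3.} Let $U_n=\eps_n^{-1}w_n(\lambda_n^2t,\lambda_nr)$ and $c_n=U_n(0,1)$. By \eqref{B1} and \eqref{B2}, $U_n-c_n$ converges locally uniformly, together with its $r$-derivative. If $|c_n|\to\infty$ and $c_n/|c_n|\to c$, then \eqref{B3} gives $\Im(\bar cq)=0$, which we have excluded.

So $U_n\to U$, and $U$ solves the free equation on $r>0$. By \eqref{B3}, $rU_r+q$ and $\Im(\bar Uq)$ are $O(r^{2\gamma})$ as $r\to0$, locally uniformly in $t$. Lemma \ref{lem:inner} therefore gives $q=q(0)e^{i\omega t}$ and $U=qK_0(\sqrt\omega r)$. Hence $a(t)=a(0)e^{i\omega t}$.

The right side of \eqref{scaleconv} is now independent of $t$, so it equals $1$. This determines $\omega$ in terms of $j$ and $\sigma_0$. Finally, $j$ is bounded by \eqref{H1}. These two facts fix $C_0$.
\end{proof}

Let $t$ be $\delta$-good, with $\delta$ small, and let $\lambda=\lambda(t)$. Then $w(t,\lambda)=O(\eps)$, so $\Theta_a(\sigma_\lambda)=O(\eps)$ in \eqref{B4}. Since $\zeta_j$ is a simple zero, $\sigma_\lambda+\alpha_*\log|a|=\zeta_j+O(\eps)$. By \eqref{B3} and \eqref{B4}, with $c=a/|a|$,
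\begin{equation}\label{B5}
|w-cP_{j,\lambda}|\lesssim\eps,\qquad|w_\sigma-cP_{j,\lambda}'|\lesssim(r/\lambda)^{2\gamma}+\eps e^\sigma\qquad(r<\lambda).
\end{equation}
Consequently the energy in this region is
\begin{equation}\label{Ein}
\cE_{r<\lambda}(w(t))=\eps e_j\lambda^{-2\eps/\alpha_*}+O(\eps^2).
\end{equation}
This allows us to remove the assumption \eqref{hyp}.

\begin{proposition}\label{prop:good}
For each $\delta>0$ and sufficiently small $\eps$, all times are $\delta$-good for every nonzero limit solution.
\end{proposition}

\begin{proof}
Suppose that for some small $\delta$ there are limit solutions $w_n\neq0$, with $\eps_n\to0$, that have bad times. There is a bad time with $\sigma_\lambda\le3/2$. Indeed, the time provided by Lemma \ref{lem:scale} will do if it is bad. Otherwise there are good and bad times arbitrarily close to each other, and their scales are comparable.

We translate so that $0$ is bad and $\lambda_n=\lambda_n(0)$ is at most twice the infimum of the scale over bad times. Then $\sigma_{\lambda_n}\le2$, and every time with scale less than $\lambda_n/2$ is good. By Lemma \ref{lem:blow}, \eqref{hyp} fails for some $L$. Along a subsequence, there are times in $I=[-L\lambda_n^2,L\lambda_n^2]$ with scale $o(\lambda_n)$.

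Fix a large $M$. Starting from such a time, move towards $0$ in steps of length $\lambda_n(t)^2$. As long as the scale is less than $\lambda_n/2$, one step changes it by a factor at most $2$. So there are good times $t',t''\in I$ with
$$
\frac{\lambda_n(t')}{\lambda_n}\in\Big[\frac18,\frac14\Big],\qquad\frac{\lambda_n(t'')}{\lambda_n}\in\Big[\frac1{2M},\frac1M\Big].
$$
The total energy is the same at these two times. By \eqref{B2}, the energies in $r>\lambda_n$ differ by $O_L(\eps_n^2)$. The energy in $\lambda_n(t)<r<\lambda_n$ is $O(\eps_n^2)$ at $t'$. At $t''$ it lies between $-o(\eps_n^2)$ and $O_M(\eps_n^2)$, because $|w_n|\lesssim\eps_n\log M$ there.

By \eqref{Ein}, the two times therefore have the same index $j$, and
$$\lambda_n(t'')^{-2\eps_n/\alpha_*}\le\lambda_n(t')^{-2\eps_n/\alpha_*}+O_L(\eps_n).$$
This says that $\log M\lesssim_L1$, which is false for large $M$.
\end{proof}

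\subsection{The frequency does not drift}

\begin{proposition}\label{prop:close}
Assume that $\Omega\ne\{0\}$. There is $j\le C_0$ such that, after a rescaling of $v$ by a factor $\lambda$ with $|\sigma_\lambda|\lesssim1$, the following holds. For all $w\in\Omega$ and all $t$, there is $|c|=1$ with
$$
\|w(t)-cP_j\|_\infty+\Big\|\frac{w(t)}{\eps q_j}-cK_0\Big\|_{L^2(0,2)\cap H^1(1,2)}=o(1).
$$
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $w\in\Omega\setminus\{0\}$ and fix a large $L$. We show that
\begin{equation}\label{outer}
|w|=o(1)\ \text{ for }r\ge\lambda(t),\qquad|y|\lesssim L^{-1}+o(1)\ \text{ for }r\ge L\lambda(t).
\end{equation}
By Proposition \ref{prop:good}, $\lambda(t')^2\le2\lambda(t)^2+o(1)|t-t'|$. Moreover, the time axis splits into intervals of length comparable to $\lambda^2$, on each of which $q(t)=m(t,\lambda(t))$ has mean $o(1)$.

Let $r\ge L\lambda(t)$. The intervals within distance $Lr^2$ of $t$ have length at most $r^2(CL^{-2}+o(1))$. The kernel $\kappa_r$ has total variation $O(r^{-2})$, and it has mass $O(1/L)$ beyond that distance. Hence $|\kappa_r*q(t)|\lesssim L^{-1}+o(1)$.

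Let $\mu(\sigma)$ be the supremum of $|w(t',r')|$ over all $t'$ and $\lambda(t')\le r'\le e^{\sigma/\eps}$. By \eqref{B1}, $|y(t,r)|\lesssim L^{-1}+o(1)+\mu(\sigma)$. Since $w(t,\lambda(t))=O(\eps)$, we get
$$\mu(\sigma)\lesssim L^{-1}+o(1)+\int_{-C}^\sigma\mu\qquad(\sigma\le0).$$
As $L$ is arbitrary, Gronwall's inequality and \eqref{H1} give \eqref{outer}.

Thus $w(t)$ is uniformly close to one of the sets $\{cP_{j,\lambda}:|c|=1,\ -C\le\sigma_\lambda\le1\}$, $j\le C_0$. These sets and $\{0\}$ are compact, pairwise disjoint and independent of $\eps$. By \eqref{B1} and \eqref{H1}, convergence in $\Omega$ is uniform in $r$. Since $\Omega$ is connected, $0\notin\Omega$ and $j$ is constant on $\Omega$.

\medskip\noindent{\bf Step 2.} We show that the exterior energy is small:
\begin{equation}\label{halo}
\int_{M\lambda(t)}^\infty|y|^2\frac{dr}r\lesssim\frac1{\log M}+o(1)\qquad\text{for large }M.
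\end{equation}
Let $\cH=1+\sup\int_{\lambda(t)}^\infty|y|^2dr/r<\infty$, where the supremum is over $w\in\Omega$ and $t$. Let $\lambda_-$ and $\lambda_+$ be the infimum and the supremum of the scale over $\Omega$.

By the Cauchy--Schwarz inequality, $|w|^2\lesssim\eps\cH(1+|\sigma|)$ for $r\ge\lambda(t)$. With \eqref{env} and \eqref{Ein}, this gives $\cE_\infty=\eps e_j\lambda(t)^{-2\eps/\alpha_*}+O(\eps^2\cH)$. Hence $\log(\lambda_+/\lambda_-)\lesssim\cH$. Put $U=w/\eps$. By \eqref{outer},
\begin{equation}\label{beta}
|U(t,\lambda_+)|+\int_{\lambda(t)}^{\lambda_+}|y|^2\frac{dr}r\lesssim\beta:=\log L+\cH/L.
\end{equation}
For $r\ge\lambda_+$ we have $e^\sigma|f(w)|\lesssim b|w|^2\le o(1)b|w|$. So \eqref{B1} gives
$$
y(\cdot,r)=\kappa_r*m(\cdot,\lambda_+)+O(\eta),\qquad\eta=o(1)\sqrt{\eps\cH}.
$$

Let $s=\log(r/\lambda_+)$, so that $y=-U_s$. We convolve the identity
$$U(\cdot,\lambda_+)=U(\cdot,r)+\int_{\lambda_+}^ry(\cdot,r')\frac{dr'}{r'}$$
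with $\kappa_r$. By \eqref{B2}, $\kappa_r*U(\cdot,r)=U(\cdot,r)+O(1)$. Also $\|\kappa_r*\kappa_{r'}-\kappa_r\|_1\lesssim r'/r$, so $\kappa_r*y(\cdot,r')=y(\cdot,r)+O(r'/r+\eta)$. Therefore
$$
|U-sU_s|\lesssim\beta+s\eta .
$$
Let $s_1\sim1/\eps$ correspond to $\sigma=2$, where $|U|\le1$. Integrating $\partial_s(U/s)$ from $s_1$, we obtain
\begin{equation}\label{ybound}
|y|\lesssim\beta/s+\eta\big(1+\log(s_1/s)\big)\qquad(0<s<s_1).
\end{equation}
Since also $|y|\lesssim1$, we get $\int_0^{s_1}|y|^2ds\lesssim\beta+\eta^2/\eps$. The region $s>s_1$ contributes $o(1)$, by \eqref{rep}. With \eqref{beta}, this gives
$$\cH\lesssim\log L+\cH/L+o(1)\cH.$$
Fixing $L$ large, we conclude that $\cH$, $\beta$ and $\lambda_+/\lambda_-$ are bounded. Now \eqref{ybound} implies \eqref{halo}.

\medskip\noindent{\bf Step 3.} Fix $w$ and $t$. Let $\lambda,\omega$ be the parameters of this good time, and let $c$ be as in \eqref{B5}. Put $\varpi=\omega/\lambda^2$ and $z=\bar cw(t)-\Phi_\varpi$.

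We use \eqref{B5} and \eqref{Phi1} for $r<\lambda/M$, goodness for $\lambda/M<r<M\lambda$, and \eqref{halo} and \eqref{Phi2} for $r>M\lambda$. Since $M$ is arbitrary, $\|z_r\|_2+|z(\lambda)|=o(\eps)$. Hence $|z|^2\le o(\eps^2)\ell(r/\lambda)$. By Taylor's formula and the equation for $\Phi_\varpi$,
$$
|\cE_\infty-\cE(\Phi_\varpi)|\lesssim\varpi|\la z,\Phi_\varpi\ra|+\|z_r\|_2^2+\eps\int b|z|^2d\sigma=o(\eps^2).
$$
By \eqref{EPhi}, all the numbers $\varpi$ agree up to a factor $1+o(1)$. We rescale so that one of them equals $1$. The claim now follows from goodness, \eqref{outer} and the bound $|w|\lesssim\eps\ell$.
\end{proof}

\section{Convergence to a standing wave}\label{s6}

\subsection{A reference operator}
The planar Laplacian has a resonance at zero. To remove it, we use $\tH=-\Delta+\delta_1$, defined by the form $\|z_r\|_2^2+|z(1)|^2$. Its resolvent kernel is
$$
\tG(\xi;r,r')=G(r,r')-\frac{G(r,1)G(1,r')}{1+G(1,1)}.
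$$
For real $\xi$ we take the boundary value from $\Im\xi<0$.

The denominator does not vanish. Off the negative axis this follows from $\tH\geq0$. For $\xi=-k^2$, if $G(1,1)$ is real then $J_0(k)=0$, and so $G(1,1)=0$. By \eqref{Green}, $|1+G(1,1)|\sim1+\log_+(1/|\mu|)$. Now write
$$
\tG=G(r,r')-G(1,r')+\frac{G(1,r')}{1+G(1,1)}\big(1+G(1,1)-G(r,1)\big).
$$
By \eqref{Green} and symmetry,
\begin{equation}\label{tG}
|\tG|\lesssim\min(\ell(r),\ell(r')),\qquad\tG=\log_+\frac{\la\xi\ra^{-1/2}}{r_>}+O(1)\quad(r\le1).
\end{equation}

For $r,r'\le R$, the functions $\xi\mapsto\tG$ are uniformly equicontinuous on $\R$. Indeed, $\partial_\xi\tG$ is bounded away from $\xi=0$, and $\tG\to1+\log_+r+\log_+r'-\log r_>$ uniformly as $\xi\to0$. Finally, \eqref{tG} and Kato's smoothing theorem \cite{Kato} give
\begin{equation}\label{Kato}
\|(e^{-it\tH}g)(r)\|_{L^2_t}\lesssim\ell(r)^{1/2}\|g\|_2.
\end{equation}

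\subsection{A linear estimate}
Fix $j$, and let $K=K_0(r)$ and $\dot K=\frac12rK_r$. Then
\begin{equation}\label{KK}
(1-\Delta)K=\delta_0,\qquad(1-\Delta)\dot K=-K.
\end{equation}
Fix a nonzero $\chi\in C_c^\infty(1,2)$ with $\chi\ge0$, and a smooth $\chi_0$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
\begin{gather*}
\|z\|_*^2=\int_{-\infty}^0|\eps z|^2e^\sigma d\sigma+\int_0^2|z|^2r\,dr+|z(1)|^2\lesssim\|z/\ell\|_\infty^2,\\
\mathcal W=\eps^2r^{\eps-2}|P_j|^{\alpha_*},\qquad\mathcal J(\xi;r)=\mathbf 1_{\xi<0}\min(1,|\xi|)J_0(\sqrt{|\xi|}\,r).
\end{gather*}
Given complex functions $z_1,z_2$ orthogonal to $\chi$, and $\nu\in\R$, define
\begin{gather*}
a_1=\frac{\la z_1,-\Delta\chi\ra}{\la K,\chi\ra},\qquad a_2=\frac{\la z_2,-\Delta\chi\ra}{\la\dot K,\chi\ra},\qquad z_\pm=z_1\pm iz_2,\\
g_\pm=\mathcal W\big((1+\alpha_*)z_1\pm iz_2\big)+a_1K\pm ia_2\dot K,\qquad h_\pm=g_\pm+z_\pm(1)\delta_1,\\
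\mathcal M=\int\chi_0K(i\nu z_1+a_2\dot K)\,r\,dr-\int\chi_0'(K\partial_rz_2-K_rz_2)\,r\,dr.
\end{gather*}
The term with $\partial_rz_2$ is understood after integration by parts. Let $\tG_+=\tG(1+\nu)$ and $\tG_-=\overline{\tG(1-\nu)}$. In the next lemma, the three terms on the right measure the errors in the linearized equation, in the absence of radiation, and in the conservation of mass.

\begin{lemma}\label{lem:lin}
Uniformly in $\nu$ and in small $\eps$,
$$
\|z_1\|_*+\|z_2\|_*\lesssim\sum_\pm\|z_\pm-\tG_\pm h_\pm\|_*+\sum_\pm|\la g_\pm,\mathcal J(1\pm\nu)\ra|+\la\nu\ra^{-1}|\mathcal M|.
$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\eps\to0$ for which the left side equals $1$ and the right side tends to zero. We suppress its index. By symmetry we may assume that $\nu\to\nu_0\in[0,\infty]$. We may also assume that $a_1,a_2$ converge and that $-\frac\eps2\log\la\nu\ra\to\sigma_0\in[-\infty,0]$. The measures $h_\pm$ are bounded and tight, and $|\tG_\pm h_\pm|\lesssim\ell$.

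\medskip\noindent{\bf Step 1: Small scales.} By \eqref{tG}, for $\sigma\le0$,
$$
\eps\tG_\pm h_\pm=\int\big(\sigma_0-\max(\sigma,\sigma')\big)_+e^{\sigma'}|P_j|^{\alpha_*}\big((1+\alpha_*)\eps z_1\pm i\eps z_2\big)d\sigma'+o(1).
$$
This integral operator is compact, so $\eps z_1\to Z_1$ and $\eps z_2\to Z_2$ strongly in $L^2((-\infty,0),e^\sigma d\sigma)$. The limits vanish for $\sigma\ge\sigma_0$. For $\sigma<\sigma_0$ they are multiples of $P_j+\alpha_*P_j'$ and $P_j$ respectively. By \eqref{nondeg}, at most one of them is nonzero.

\medskip\noindent{\bf Step 2: The case $\nu_0=\infty$.} If $\sigma_0$ is finite, then $\la g_-,\mathcal J(1-\nu)\ra\to-Z_1'(\sigma_0^-)+iZ_2'(\sigma_0^-)$. This limit is zero, so $Z_1=Z_2=0$. The same conclusion is trivial if $\sigma_0=-\infty$. Moreover, $\tG_\pm h_\pm(r)\to0$ for each $r>0$, by \eqref{Green}. Hence $\|z_\pm\|_*\to0$, which is a contradiction.

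\medskip\noindent{\bf Step 3: The case $\nu_0<\infty$.} Now $\sigma_0=0$. Since $P_j(0)=0$, we have $Z_1=0$. Put $q=-Z_2'(0^-)$. The functions $\tG_\pm h_\pm$ converge pointwise and in $L^2(0,2)$. We keep the names $z_\pm,z_1,z_2,a_1,a_2,\nu$ for the limits. The functions $z_\pm$ are bounded at infinity and orthogonal to $\chi$, and
$$
(1\pm\nu-\Delta)z_\pm=g_\pm:=\pm iq\delta_0+a_1K\pm ia_2\dot K.
$$
By these equations, $(1-\Delta)z_2=i\nu z_1+a_2\dot K$ for $r>0$. So the condition $\mathcal M=0$ becomes
\begin{equation}\label{Wr}
\lim_{r\to0}r(K\partial_rz_2-K_rz_2)=0.
\end{equation}

If $\nu=0$, then $z_1=-a_1\dot K$ and $z_2=qK+a_2G(1)\dot K$. Condition \eqref{Wr} says that $a_2\la\dot K,K\ra=0$. Hence $a_2=0$.

If $\nu>0$, put $c_0=a_1/\nu+ia_2/\nu^2$, $c_1=iq-c_0$ and $z^0_\pm=(ia_2/\nu)\dot K\pm c_0K$. By \eqref{KK},
$$(1\pm\nu-\Delta)z^0_\pm=g_\pm\mp c_1\delta_0.$$
We claim that $z_\pm=z_\pm^0$.
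\begin{itemize}
\item If $\nu<1$, then $z_\pm-z^0_\pm=\pm c_1K_0(\sqrt{1\pm\nu}\,r)$. Condition \eqref{Wr} gives $c_1\log(1-\nu^2)=0$, so $c_1=0$.
\item If $\nu=1$, boundedness at infinity forces $c_1=0$. Then $z_+=z_+^0$ and $z_--z_-^0$ is a constant. This constant vanishes by \eqref{Wr}.
\item If $\nu>1$, then $\la g_-,\mathcal J(1-\nu)\ra=0$ gives $c_1=0$. By the resolvent identity, $z_\pm$ is the free resolvent applied to $g_\pm$. So $z_\pm=z_\pm^0$.
\end{itemize}

In all cases $z_1$ is a multiple of $\dot K$ and $z_2$ is a multiple of $K$. Both are orthogonal to $\chi$, so both vanish. Then $q=0$, and hence $Z_2=0$. This again contradicts the normalization.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:perp}, it suffices to treat $v$.

\medskip\noindent{\bf Step 1: The case $\Omega=\{0\}$.} Let $1/q+1/\rho=1/2$ and $1/\varrho=2-q/2$, with $q>2$ close to $2$. Then
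$$\|F(v)\|_{\rho'}\le\|r^{\eps-2}|v|^{p-q}\|_\varrho\,\|v\|_\rho^{q-1}.$$
The first factor tends to zero as $t\to\infty$, by \eqref{H1} and dominated convergence. The planar Strichartz estimates and a continuity argument give $v\in L^q_tL^\rho$ and $F(v)\in L^{q'}_tL^{\rho'}$. So $v$ scatters in $L^2$, and by \eqref{H1conv} also in $H^1$. This is case (i).

\medskip\noindent{\bf Step 2: Modulation.} Assume now that $\Omega\ne\{0\}$. We rescale as in Proposition \ref{prop:close}, which preserves \eqref{env}. We have $e^{it\Delta}v_+\to0$ in $H^1_{\rm loc}$. So by \eqref{H1conv}, for $t\ge T_0$ with $T_0$ large, $v(t)$ satisfies the conclusion of Proposition \ref{prop:close}, with the supremum restricted to $|\sigma|\le1/\eps$.

By \eqref{Phi2}, as $\eps\to0$ and $\omega\to1$,
\begin{equation}\label{PhiK}
\frac{\Phi_\omega}{\eps q_j}\to K,\qquad\frac{\partial_\omega\Phi_\omega}{\eps q_j}\to\dot K\qquad\text{in }L^1\cap L^2 .
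\end{equation}
Hence we can define $\theta(t)$ and $\omega(t)=1+o(1)$ by $\la v,\chi\ra=e^{i\theta}\la\Phi_\omega,\chi\ra$. Write $v=e^{i\theta}(\Phi_\omega+z)$. Then $\la z,\chi\ra=0$ and
\begin{equation}\label{zsmall}
\|z\|_{L^2(0,2)\cap H^1(1,2)}=o(\eps),\qquad\sup_{|\sigma|\le1/\eps}|z|=o(1).
\end{equation}
With $D=-i\partial_t$, we have
\begin{equation}\label{zeq}
\begin{gathered}
(D-\Delta)(e^{i\theta}z)=e^{i\theta}\tilde g+\se,\\
\tilde g=F(\Phi_\omega+z)-F(\Phi_\omega)-(\theta'-\omega)\Phi_\omega+i\omega'\partial_\omega\Phi_\omega .
\end{gathered}
\end{equation}
Define $a_1,a_2,g=g_+$ and $h=h_+$ as above, from $z_1=\Re z(t)$ and $z_2=\Im z(t)$. Testing \eqref{zeq} against $\chi$ gives
\begin{equation}\label{mod}
|\eps q_j(\theta'-\omega)+a_1|+|\eps q_j\omega'-a_2|\le o(1)\|z\|_*+C\|\se\|_{L^1(1,2)}.
\end{equation}
In particular, $\theta'=1+o(1)$ if $T_0$ is large. The last term in \eqref{mod} is integrable and bounded for $t\geq T_0$, so it lies in $L^2_t$.

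\medskip\noindent{\bf Step 3: Square integrability.} Let $I=[T_0,T]$. We extend $z,\tilde g,g,h$ by zero outside $I$, and we extend $\theta-t$ by constants. We write $C_v$ for constants that may depend on $v$ and $\eps$, but not on $T$. Put
$$
A=\sup_r\frac{\|z(\cdot,r)\|_{L^2_t}}{\ell(r)}<\infty,\qquad B=\big\|\|z\|_*\big\|_{L^2_t}\lesssim A.
$$
Then $\|h\|_{L^1_rL^2_t}\lesssim B$. Replacing $F(\Phi_\omega+z)-F(\Phi_\omega)$ by $\mathcal W((1+\alpha_*)z_1+iz_2)$ causes an error in $L^1_rL^2_t$ of at most
$$
A\int(1+|\sigma|)e^\sigma\sup_{t\in I,\,0\le\tau\le1}|f'(\Phi_\omega+\tau z)-f_*'(P_j)|\,d\sigma.
$$
This is $o(1)A$, by \eqref{zsmall}, \eqref{env} and dominated convergence. With \eqref{PhiK} and \eqref{mod}, we obtain $\|\tilde g-g\|_{L^1_rL^2_t}\le o(1)A+C_v$.

We now write \eqref{zeq} in terms of $\tH$ and use Duhamel's formula. The contributions of $z(T_0)$, $z(T)$ and $\se$ are controlled by \eqref{Kato}. That of $\tilde g-g$ is controlled by \eqref{tG} and Plancherel's theorem. Thus
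\begin{equation}\label{E1}
\sup_r\ell^{-1}\big\|e^{i\theta}z-\tG(D)(e^{i\theta}h)\big\|_{L^2_t}\le o(1)A+C_v.
\end{equation}
In particular,
\begin{equation}\label{AB}
A\lesssim B+C_v.
\end{equation}

Next, the free Duhamel formula gives $\|\int e^{-it\Delta}(e^{i\theta}\tilde g)dt\|_2\le C_v$. By Plancherel's theorem for the Hankel transform, with $\xi=-k^2$, this implies
\begin{equation}\label{E2}
\Big\|\int\mathcal J(D;r)(e^{i\theta}g)\,r\,dr\Big\|_{L^2_t}\le o(1)A+C_v.
\end{equation}

To remove the phase, let $n(\xi)$ range over a bounded and uniformly equicontinuous family of multipliers. Then, uniformly over the family,
$$\|e^{-i\theta}n(D)e^{i\theta}-n(D+1)\|_{L^2_t\to L^2_t}=o(1).$$
Indeed, by mollification we can approximate $n$ uniformly by multipliers whose kernels are supported in a fixed bounded interval. On intervals of that length, $e^{i(\theta-t)}$ is constant up to $o(1)$.

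We apply this to $\tG/\ell(r)$ and $\mathcal J$, for radii at most $R$. The part of $h$ beyond $R$ is $O(e^{-R/2}A)$ in $L^1_rL^2_t$, and $R$ is arbitrary. So \eqref{E1} and \eqref{E2} give
\begin{equation}\label{E12}
\big\|\|z-\tG(D+1)h\|_*\big\|_{L^2_t}+\Big\|\int\mathcal J(D+1;r)g\,r\,dr\Big\|_{L^2_t}\le o(1)A+C_v.
\end{equation}

Finally, we insert $v=e^{i\theta}(\Phi_\omega+z)$ in the local mass identity
$$
\frac d{dt}\int\chi_0|v|^2r\,dr=2\int\chi_0'\Im(\bar vv_r)r\,dr-2\Im\int\chi_0\bar v\se\,r\,dr
$$
and divide by $2\eps q_j$. We use \eqref{PhiK}, \eqref{Phi2} and \eqref{mod} for the linear terms, and \eqref{zsmall} for the quadratic terms. The jumps at the ends of $I$ are bounded in $H^{-1}_t$. This gives
\begin{equation}\label{E3}
\Big\|\int\big(\chi_0K(\partial_tz_1+a_2\dot K)-\chi_0'(K\partial_rz_2-K_rz_2)\big)r\,dr\Big\|_{H^{-1}_t}\le o(1)A+C_v.
\end{equation}

Apply Lemma \ref{lem:lin} to the time Fourier transforms of $z_1,z_2$ at frequency $\nu$, and take the $L^2$ norm in $\nu$. The terms with the minus sign are the complex conjugates of the terms with the plus sign at $-\nu$. By \eqref{E12} and \eqref{E3}, $B\le o(1)A+C_v$. Together with \eqref{AB}, this gives $A\le C_v$ uniformly in $T$, once $\eps$ is small. This fixes $p_0$.

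\medskip\noindent{\bf Step 4: Convergence in $H^1$.} From now on $\eps$ is fixed and $T=\infty$. For each $r>0$, the function $z(\cdot,r)$ is square integrable and uniformly continuous, so it tends to zero. Hence every $w(0)$, $w\in\Omega$, has the form $c\Phi_\omega$. By Lemma \ref{lem:Omega} and \eqref{EPhi}, the value $\omega=\omega_\infty$ is the same for all of them. Thus $\omega(t)\to\omega_\infty$, and $\theta'(t)\to\omega_\infty$ by \eqref{mod}.

Let $\rho=e^{i\theta}z-e^{it\Delta}v_+$. It is bounded in $L^2$, and by \eqref{H1conv},
\begin{equation}\label{rho}
\|\rho_r(t)\|_2+\|\tH^{1/2}\rho(t)\|_2\to0.
\end{equation}
It remains to show that $\|\rho\|_2\to0$. By Step 3, \eqref{env}, \eqref{Phi2} and \eqref{mod}, we have $\ell^{1/2}\tilde g\in L^1_rL^2_t$ and $z(\cdot,1)\in L^2_t$. The dual of \eqref{Kato} then shows that $e^{it\tH}(e^{i\theta}z)$ converges in $L^2$, say to $z_\infty$. Therefore
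$$
\|\rho\|_2^2-\la\rho,e^{-it\tH}z_\infty\ra+\la\rho,e^{it\Delta}v_+\ra\to0.
$$
The operators $\tH^{1/2}$ and $(-\Delta)^{1/2}$ have dense range, so both inner products tend to zero by \eqref{rho}. Hence
$$v(t)-e^{i\theta(t)}\Phi_{\omega_\infty}-e^{it\Delta}v_+\to0\quad\text{in }H^1.$$
Undoing the rescalings and adding $u_\perp$, we obtain case (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPST03} N. Burq, F. Planchon, J. Stalker and A. S. Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential, J. Funct. Anal. 203 (2003).
\bibitem{BPST04} N. Burq, F. Planchon, J. Stalker and A. S. Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger equations with potentials of critical decay, Indiana Univ. Math. J. 53 (2004).
\bibitem{CFNT} C. Cacciapuoti, D. Finco, D. Noja and A. Teta, The point-like limit for a NLS equation with concentrated nonlinearity in dimension three, arXiv:1511.06731.
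\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).
\bibitem{JL} J. Jendrej and A. Lawrie, Soliton resolution for the energy-critical nonlinear wave equation in the radial case, Ann. PDE 9 (2023).
\bibitem{Jia} Q. Jia, Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data, arXiv:2608.20072.
\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{KMVZ} R. Killip, J. Murphy, M. Visan and J. Zheng, The focusing cubic NLS with inverse-square potential in three space dimensions, Differential Integral Equations 30 (2017).
\bibitem{KTV} R. Killip, T. Tao and M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, J. Eur. Math. Soc. 11 (2009).
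\bibitem{KKO} K. Kim, S. Kwon and S.-J. Oh, Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class, Amer. J. Math.
\bibitem{KK} A. I. Komech and A. A. Komech, Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field, Arch. Ration. Mech. Anal. 185 (2007).
\bibitem{LS} B. Liu and A. Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv preprint.
\bibitem{Liu} X. Liu, Global well-posedness and scattering for the mass-critical NLS with an inverse-square potential, arXiv:2612.07336.
\bibitem{LMM} J. Lu, C. Miao and J. Murphy, Scattering in $H^1$ for the intercritical NLS with an inverse-square potential, J. Differential Equations 264 (2018).
\bibitem{Mizu} T. Mizumachi, Asymptotic stability of small solitons for 2D nonlinear Schr\"odinger equations with potential, J. Math. Kyoto Univ. 47 (2007).
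\bibitem{Miz} H. Mizutani, Remarks on endpoint Strichartz estimates for Schr\"odinger equations with the critical inverse-square potential, J. Differential Equations 263 (2017).
\bibitem{MNN} D. Mukherjee, P. T. Nam and P.-T. Nguyen, Uniqueness of ground state and minimal-mass blow-up solutions for focusing NLS with Hardy potential, J. Funct. Anal. 281 (2021), arXiv:1907.06964.
\bibitem{Nak} K. Nakanishi, Global dynamics above the first excited energy for the nonlinear Schr\"odinger equation with a potential, arXiv:1603.02361.
\bibitem{NS} K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the cubic NLS equation in 3D, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem{RS} I. Rodnianski and W. Schlag, Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials, Invent. Math. 155 (2004).
\bibitem{Sim} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997).
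\bibitem{Suz} T. Suzuki, Critical case of nonlinear Schr\"odinger equations with inverse-square potentials; for the statements on $\R^d$ used here, see \cite[Theorem 3]{MNN} and the work of Suzuki cited there.
\bibitem{Tao04} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation, Dyn. Partial Differ. Equ. 1 (2004).
\bibitem{Tao07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{YZZ} K. Yang, C. Zeng and X. Zhang, The uniqueness of the ground state and the dynamics of nonlinear Schr\"odinger equation with inverse square potential, arXiv:2603.10338.
\end{thebibliography}

\end{document}
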